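\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\sinc}{sinc}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}

\begin{document}
\title{Smallest slabs of the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the part of the hypercube $[-1,1]^d$ that lies within distance $t$ of a hyperplane through the origin. Vitali Milman conjectured that, whatever $t$, the least possible volume of such a slab is reached when the hyperplane is orthogonal to a diagonal of a face of the hypercube. This is known when $d\leq3$, when $t\leq3/4$, and when $t>\sqrt{d-1}$. The conjecture is proven here for all $d$ and all $t$. Moreover, the face can always be taken of dimension $1$, $2$, $3$, or $d$.
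\end{abstract}
\maketitle

\section{Introduction}

Given a unit vector $a$ of $\mathbb{R}^d$ and a positive number $t$, the points $x$ of $[-1,1]^d$ such that $|a\cdot x|\leq t$ form a slab of the hypercube. Its volume is $2^d(1-2F(t))$, where
$$
F(t)=\P(a_1U_1+\dots+a_dU_d>t)
$$
and the $U_i$ are independent and uniform on $[-1,1]$. Vitali Milman conjectured that, when $t$ is fixed, the least volume is obtained with a vector whose non-zero coordinates are all equal (see \cite{BK,HTW,KK1}).

Franck Barthe and Alexander Koldobsky proved the conjecture when $d=2$, and in all dimensions when $t\leq3/4$ \cite{BK}. Hermann K\"onig and Alexander Koldobsky treated dimension $3$ \cite{KK1}. The case when $t>\sqrt{d-1}$ follows from \cite{MSZZ}. In dimension $4$, the minimum has recently been conjectured on the basis of numerical computations \cite{BDLM}. Xinjie He, Tomasz Tkocz, and Katarzyna Wyczesany showed that $F(t)$ is at most $1.3451\ldots$ times the Gaussian tail of the same variance \cite{HTW}. They conjectured that this factor can be dropped when $t>1.04288\ldots$, and that coordinate slabs remain minimal up to $t=2\sqrt2-2$.

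Here, Milman's conjecture is proven in full. When $d\geq3$, the least volume is reached by a vector with $k$ equal non-zero coordinates, where $k=1$ up to $t=2\sqrt2-2$, then $k=2$ up to $t=1.012\ldots$, and then $k=3$ or $k=d$ (Theorem~\ref{main}). Both conjectures from \cite{HTW} follow, as does the value of the minimum conjectured in \cite{BDLM}.

The proof relies on the two classical volume formulae for the hypercube: a sum over its vertices \cite{BS} and a Fourier integral \cite{Ball,Polya}. As is done for sections in \cite{Pournin}, the Lagrange multiplier is eliminated between two coordinates, and the resulting equation is shown to fail when they differ. That equation is derived in Section~\ref{s2}. It is shown in Section~\ref{s3} that it only has to be examined at one value of $t$. This is done with the first formula in Section~\ref{s4}, when a few equal coordinates carry most of the norm, and with the second in Section~\ref{s5} otherwise. Narrow slabs and the main result are treated in Section~\ref{s6}. Several steps end with numerical values of explicit elementary functions. These are rounded in the direction that weakens the estimate.

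\section{Volume formulae for slabs of the hypercube}\label{s2}

Only the non-zero coordinates of $a$ matter. They are denoted by $a_1\geq\dots\geq a_n>0$ and called the \emph{weights}. Denote by $f$ the density of $S=\sum a_iU_i$. It is even, and non-increasing on $[0,+\infty[$. According to \cite{BS},
\begin{equation}\label{vertex}
F(t)=\sum_{\varepsilon\in\{-1,1\}^n}\frac{\varepsilon_1\cdots\varepsilon_n\,(a\cdot\varepsilon-t)_+^n}{2^n\,n!\,a_1\cdots a_n}.
\end{equation}
In particular, $F$ is a continuously differentiable function of $t$ and of the weights when $n\geq2$. Write $F_k$ and $f_k$ for $F$ and $f$ when there are $k$ weights, all equal to $1/\sqrt k$. For positive $t$, with $t\geq1/\sqrt3$ in the third formula and $t\geq1$ in the fourth,
$$
F_1=\frac{(1-t)_+}2,\quad F_2=\frac{(\sqrt2-t)_+^2}4,\quad F_3=\frac{\sqrt3(\sqrt3-t)_+^3}{16},\quad F_4=\frac{(2-t)_+^4}{24}.
$$

The characteristic function of $S$ is $\prod\sinc(a_is)$, where $\sinc u=\sin(u)/u$. Note that
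\begin{equation}\label{mix}
\sinc(bs)\sinc(cs)=\frac1{4bc}\int_{(b-c)^2}^{(b+c)^2}\sinc(\sqrt w\,s)\,dw .
\end{equation}
By induction, a sum $Y=\sum c_iU_i$ with $\sum c_i^2=\rho^2$ has the law of $\sqrt W\,U$, where $U$ is uniform on $[-1,1]$, $W$ is independent of $U$, and $\E W=\rho^2$. Conditioning on $W$ and applying Jensen's inequality to the least concave majorant gives Gauss's inequality
\begin{equation}\label{gauss}
\P(Y>y)\leq\frac12\Big(1-\frac y\rho\Big)\quad\text{if }0\leq y\leq\frac{2\rho}3,
\end{equation}
as well as
\begin{equation}\label{stop}
\E(Y+y)_+\leq\begin{cases}\E(\rho U+y)_+&\text{if }\rho\geq3|y|,\\ y_++\rho^2/(27|y|)&\text{otherwise.}\end{cases}
\end{equation}
The even moments of $U$ are at most those of a Gaussian of variance $1/3$. Hence,
\begin{equation}\label{mom}
\E Y^6\leq\frac{5\rho^6}9,\qquad \E Y^8\leq\frac{35\rho^8}{27},\qquad \P(Y>y)\leq e^{-3y^2/(2\rho^2)}\quad(y>0).
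\end{equation}

From now on, $d\geq3$ and $M_d(t)$ is the maximum of $F(t)$ over the unit sphere of $\mathbb{R}^d$. A unit vector is called \emph{extremal} at $t$ when $F(t)=M_d(t)>0$ and $n$ is least possible for this property. Let $T_i(y)$ stand for $\P(S-a_iU_i>y)$.

\begin{lem}\label{lagr}
If $a$ is extremal at $t$ and $n\geq2$, then for every $i$,
\begin{equation}\label{facet}
T_i(t\pm a_i)=F(t)\mp a_i(1\mp a_it)f(t).
\end{equation}
In addition, $a_i+a_j\leq1/t$ whenever $a_i\neq a_j$.
\end{lem}
\begin{proof}
Denote by $\partial_i$ the derivative with respect to $a_i$. By homogeneity, $\sum a_i\partial_iF=tf$. The Lagrange multipliers theorem therefore gives $\partial_iF=ta_if$. As $F(t)$ is the average of $T_i$ over $[t-a_i,t+a_i]$,
$$
2a_if=T_i(t-a_i)-T_i(t+a_i)\quad\text{and}\quad 2\partial_i(a_iF)=T_i(t-a_i)+T_i(t+a_i),
$$
which proves (\ref{facet}). If $a_i>a_j$, it follows that
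$$
T_j(t+a_j)-T_i(t+a_i)=(a_i-a_j)\big(1-t(a_i+a_j)\big)f(t).
$$
The two terms on the left are the averages of the tail of $S-a_iU_i-a_jU_j$ over intervals with the same right endpoint, the first interval being the longer. Hence, their difference is non-negative. Finally, $f(t)>0$ because $F(t)>0$.
\end{proof}

Consider two weights $b=a_i$ and $c=a_j$ such that $b>c$. Put $A=b+c$, $B=b-c$, $Y=S-a_iU_i-a_jU_j$, and
$$
Q_{ij}(t)=\frac{\P(AU+Y>t)+\P(BU+Y>t)}2-F(t).
$$
By (\ref{mix}), $F(t)$ is the average of $\P(\sqrt w\,U+Y>t)$ over an interval of center $b^2+c^2$ and radius $2bc$. Differentiating with respect to the radius yields
\begin{equation}\label{rot}
a_i\partial_jF-a_j\partial_iF=\frac{a_i^2-a_j^2}{a_ia_j}\,Q_{ij}(t).
\end{equation}
Thus $Q_{ij}(t)$ has the sign of the variation of $F(t)$ when the two weights are brought closer at constant norm. It vanishes when $a$ is extremal at $t$.

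When $Y=0$, $Q_{ij}$ is the odd Lipschitz function $C$ that vanishes beyond $A$ and satisfies
\begin{equation}\label{C}
C(t)=-\frac{c^2t}{2bAB}\ \text{ on }[0,B],\qquad C(t)=\frac{A-t}{8bc}\Big(t-\frac{b^2+c^2}A\Big)\ \text{ on }[B,A].
\end{equation}
If $b^2+c^2=1$, then $C(t)>0$ exactly when $A>\max\{t,1/t\}$. This recovers the planar case \cite{BK}:
\begin{equation}\label{plane}
F\leq\max\{F_1,F_2\}\quad\text{when }n\leq2.
\end{equation}

The Fourier transform of $-C'$ is $b^2c^2s^4\chi(bs,cs)/45$, where
\begin{align}
\chi(u,z)&=\frac{45}{u^2z^2}\Big(\frac{\sinc(u-z)+\sinc(u+z)}2-\sinc u\,\sinc z\Big)\label{chi1}\\
&=15\,\frac{J(u)\sinc z-J(z)\sinc u}{u^2-z^2}\label{chi2}\\
&=90\sum_{m\geq1}\frac{\sinc u}{\pi^2m^2-u^2}\,\frac{\sinc z}{\pi^2m^2-z^2}\label{chi3}
\end{align}
and $J(u)=3(\sin u-u\cos u)/u^3$. The last equality is due to the partial fraction expansion of the cotangent. Hence, $C=-b^2c^2K'''/45$ for an even function $K$ supported by $[-A,A]$, with Fourier transform $\chi(bs,cs)$. On $[0,A]$, the function $K''$ increases and then decreases to $0$ by (\ref{C}), and its integral vanishes. It follows that $K$ is a probability density, non-increasing on $[0,A]$. Its variance is $(b^2+c^2)/7$. In general,
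\begin{equation}\label{Qp}
Q_{ij}=-\frac{a_i^2a_j^2}{45}\,p''',
\end{equation}
where $p$ is the convolution of $K$ with the law of $Y$. It will be called the \emph{density of the pair} $(a_i,a_j)$.

\section{Balancing two weights}\label{s3}

Call a function unimodal on an interval when it is non-decreasing and then non-increasing there. Assume that a continuous function $g$ is non-positive on $[m,r]$, and non-negative and unimodal on $[r,+\infty[$. Its average $g_c(t)$ over $[t-c,t+c]$ then satisfies
\begin{equation}\label{avg}
g_c\text{ is unimodal on }[\max\{m+c,r-c\},+\infty[.
\end{equation}
Indeed, $g(t+c)-g(t-c)$ is non-negative there as long as $t-c\leq r$, and afterwards it can only change sign from positive to negative.

\begin{lem}\label{shape}
Let $p$ be the density of a pair of weights of a vector $a$ of any norm. Put $h=p''$ and $q=-p'''$. There exist $0<r_1\leq r_2\leq r_3$ such that
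\begin{enumerate}
\item[(i)] $h\leq0$ on $[0,r_1]$ and $h\geq0$ on $[r_1,+\infty[$,
\item[(ii)] $q\leq0$ on $[r_1,r_2]$, and $q$ is non-negative and unimodal on $[r_2,+\infty[$ with a maximum at $r_3$,
\item[(iii)] $r_1^2\leq2\|a\|^2$ and $r_3^2\leq5\|a\|^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Assertions (i) and (ii) hold for $K$ by (\ref{C}). Assume that they hold for $p$, and add a weight $c$. The integral of $h$ over $[0,+\infty[$ vanishes, so its integral over any $[0,y]$ is non-positive. Therefore, $h_c\leq0$ on $[0,m]$ where $m=\max\{c,r_1-c\}$. By (\ref{avg}), $h_c$ is unimodal on $[m,+\infty[$. As it has compact support and integral $0$, it satisfies (i). Take for the new $r_2$ the largest point where $h_c$ is maximal. This point is at least $\max\{r_1+c,r_2-c\}$, because $h_c$ is non-decreasing from $m$ up to that value. Applying (\ref{avg}) to $q$ then proves (ii).

Now put $u=-p'$. The probability density $2tu(t)$ on $[0,+\infty[$ has second moment three times the variance of $p$, hence at most $\|a\|^2$. As $u$ is non-decreasing on $[0,r_1]$, this moment is at least $r_1^2/2$. Next, consider $D=(r_3-t)u'+2u$, whose derivative is $(r_3-t)q+u'$. This derivative is non-positive on $[r_1,r_2]$. On $[r_2,r_3]$, it is at most $u'(r_3)\leq0$ because $q=u''$ is non-decreasing. As $D(r_3)\geq0$, it follows that $D\geq0$ on $[r_1,r_3]$, and this is obvious on $[0,r_1]$. Hence $u/(r_3-t)^2$ is non-decreasing on $[0,r_3[$. The second moment is then at least that of the density proportional to $t(r_3-t)^2$ on $[0,r_3]$, which is $r_3^2/5$.
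\end{proof}

\begin{lem}\label{persist}
If $a_j<a_1<\tau$ and $Q_{1j}(\tau)>0$, then $Q_{1j}(t)>0$ for all $t\geq\tau$ such that $F(t)>0$.
\end{lem}
\begin{proof}
With the above notation, it is first shown that
\begin{equation}\label{refl}
h(x)\leq h(y)\quad\text{whenever }x\leq y,\ x+y\geq2a_1,\text{ and }h(y)<0.
\end{equation}
This holds for $K''$ because $|x|\leq y$. Assume that it holds for $h$, and add a weight $c\leq a_1$. Let $x$ and $y$ satisfy the assumptions of (\ref{refl}) for $h_c$. In particular, $y-c<r_1$. One has
$$
2c\,\big(h_c(y)-h_c(x)\big)=\int_{\max\{y-c,x+c\}}^{y+c}\big(h(z)-h(x+y-z)\big)dz .
$$
In this integral, $-r_1<2a_1-y-c\leq x+y-z\leq y-c<r_1$, so that $h(x+y-z)\leq0$. The integrand is thus non-negative when $h(z)\geq0$, and by (\ref{refl}) otherwise. This proves (\ref{refl}).

Since $h'(\tau)<0$, (\ref{refl}) implies $h(\tau)\geq0$. Lemma~\ref{shape} then gives $\tau>r_2$. By unimodality, $q$ remains positive from $\tau$ to the end of the support of $p$, which is $\sum a_i$.
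\end{proof}

\begin{lem}\label{merge}
If $a$ is extremal at $t$, $a_1=a_2$, and $1\leq t\leq2a_1$, then $n\leq3$ and all the weights coincide.
\end{lem}
\begin{proof}
Assume that $n\geq4$, and move $(a_3,a_4)$ to $(\sqrt{a_3^2+a_4^2},0)$ at constant norm. Along the way, let $-u$ be the derivative of the density of that pair in $(a_3,\dots,a_n)$. By (\ref{Qp}), $Q_{34}(t)$ has the sign of
$$
u(t+2a_1)-2u(t)+u(t-2a_1).
$$
The last term is non-positive. Since $1-2a_1^2\leq1/2$, Lemma~\ref{shape} gives $r_1\leq1$, and $0\leq u(t+2a_1)\leq u(t)$. Hence $F(t)$ does not decrease, which contradicts the minimality of $n$.

Now assume that $n=3$ and $a_3<a_1$, and vary $a_3$ subject to $2a_1^2+a_3^2=1$. By (\ref{vertex}), when $a_3\leq2a_1-t$,
$$
F(t)=\frac{3(2a_1-t)^2+1-2a_1^2}{24a_1^2},
$$
which is strictly convex in $1/a_1$. No critical point of that closed range is a local maximum. When $a_3>2a_1-t$, $F(t)=(2a_1+a_3-t)^3/(48a_1^2a_3)$. Its derivative has the sign of $t-1/(a_1+a_3)$, an increasing function of $a_3$. There is no local maximum in that range either.
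\end{proof}

\section{Cutting near the diagonals of small faces}\label{s4}

Consider the number
$$
t_0=\frac{\pi}{2\sqrt{2.27}}=1.042574\ldots
$$
In this section and the next, $a$ is a unit vector whose weights are not all equal. Let $k$ be the number of weights equal to $a_1$, and put $w=1-ka_1^2$ and $\omega=w/a_1^2$. The value at which the functions $Q_{1j}$ will be examined is
$$
\tau=\begin{cases}
\max\{t_0,2a_1\}&\text{if }k=2,\\
2.1\,a_1&\text{if }k=3\text{ and }\omega\leq0.9,\\
\max\{t_0,2.14\,a_1\}&\text{if }k=3\text{ and }\omega>0.9,\\
t_0&\text{otherwise.}
\end{cases}
$$

\begin{lem}\label{range}
If $a$ is extremal at some $t\geq t_0$, then $t\geq\tau$, $a_1+a_{k+1}\leq1/\tau$, and $a_1\leq0.83$.
\end{lem}
\begin{proof}
By Lemma~\ref{lagr}, $a_1t\leq1$ and
$$
F(t)=\frac{1-a_1t}2\,T_1(t-a_1)+\frac{1+a_1t}2\,T_1(t+a_1).
$$
If $a_1>0.83$, this is at most $(1-0.83t)/4+e^{-16}$ by (\ref{mom}). That affine function is below the tangent to $F_3$ at $t_0$ when $t\geq t_0$, and $F_3$ is convex. Hence $a_1\leq0.83$.

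By Lemma~\ref{lagr}, it remains to show that $t\geq\tau$. Lemma~\ref{merge} gives $t>2a_1$ when $k\geq2$. Assume therefore that $k=3$ and $2a_1<t<\tau$. Write $t/a_1=2+\zeta$ and $s=1/t^2$, so that $s\leq0.92$ and $\omega=(2+\zeta)^2s-3$. Put $\ell=1-\zeta$ and $Z=\sum_{i>3}a_iU_i/a_1$. By (\ref{vertex}),
$$
48F(t)\leq\E(\ell+Z)_+^3=\ell^3+\ell\omega+\tfrac12\E(|Z|-\ell)_+^3 .
$$
Since $(y-\ell)_+^3\leq y^6/(64\ell^3)$, it follows from (\ref{mom}) that $48F(t)$ is at most
$$
\Gamma=4s-2+\zeta^2\big(3(1-s)-\zeta(1+s)\big)+\frac{5\omega_+^3}{1152\,\ell^3}.
$$
The functions $\Gamma$, $F_3$, and $F_4$ are convex in $s$. The tangents to the last two at $s_1=1/1.21$ show that $48\max\{F_3,F_4\}\geq L$, where $L=1.312+4.14(s-s_1)$ if $s\geq s_1$ and $L=1.312+3.89(s-s_1)$ otherwise. Either $\zeta\leq0.1$ and $s\geq0.68$ (as $\omega>0$), or $\zeta\leq0.14$ and $s\geq0.85$ (as $\omega>0.9$). By convexity, the following values imply $\Gamma<L$ in both cases.
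$$
\begin{array}{c|cccc}
s&0.68&s_1&0.85&0.92\\\hline
\zeta\leq&0.1&0.1&0.14&0.14\\
\Gamma\leq&0.730&1.311&1.409&1.697\\
L\geq&0.742&1.312&1.4095&1.699
\end{array}
$$
Since $d\geq n\geq4$, this contradicts the extremality of $a$.
\end{proof}

The next lemma relies on an estimate whose proof is deferred to the end of the section.

\begin{prop}\label{quartic}
If $X=\sum c_iU_i$ with $\sum c_i^2=1$, then $\E[X^4-2(|X|-\delta)_+^4]$ is at least $0.107$, $0.125$, and $0.141$ when $\delta$ is at least $0.284$, $0.305$, and $0.325$, respectively.
\end{prop}

\begin{lem}\label{near}
Assume that $k=2$ and $\omega\leq0.95$, or $k=3$ and $\omega\leq0.9$, or $k=4$ and $w\leq0.16$. Then $Q_{1j}(\tau)>0$ for some $j>k$.
\end{lem}
\begin{proof}
Let $g$ be the density of $a_1(U_1+\dots+U_k)$, and put $Y=\sum_{j>k}a_jU_j$. At $\tau$, one has $\sum_ja_j\partial_jF=\tau f$ and $\sum_{j>k}a_j\partial_jF=\E[Yg(\tau-Y)]$. Hence, by (\ref{rot}),
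$$
\sum_{j>k}(a_1^2-a_j^2)Q_{1j}(\tau)=a_1^2\tau f-a_1\partial_1F=\frac1k\,\E\big[(Y-\tau w)g(\tau-Y)\big].
$$
Put $Z=Y/a_1$, $z=\tau/a_1$, and $\theta=z\omega/(k+\omega)$. By (\ref{vertex}), it suffices to prove the positivity of
$$
I=\E\Big[(Z-\theta)\sum_{i=0}^k(-1)^i\binom ki(k-2i-z+Z)_+^{k-1}\Big].
$$
In all three cases, the terms such that $i\geq2$ have a non-negative sum, which vanishes unless $Z>\theta$. They are discarded.

If $k=2$, then $z=2$. By (\ref{stop}), (\ref{mom}), and the inequality $y(y-2)_+\leq0.0009y^8$,
$$
I\geq\frac\omega6-\theta\,\E Z_+-\E|Z|(|Z|-2)_+\geq\omega\Big(\frac16-\frac{\sqrt\omega}{2(2+\omega)}-0.0012\,\omega^3\Big).
$$
The last factor is decreasing on $]0,0.95]$ and positive at $0.95$.

If $k=3$, then $z=2.1$ and
$$
I\geq\frac{\omega(0.99-\omega)}{10(3+\omega)}-\frac12\E\,e_\theta(|Z|),
$$
where $e_\theta(y)=3(y-\theta)(y-1.1)_+^2-(y+\theta)(y-0.9)_+^2$ is non-increasing in $\theta$. One has $e_0(y)\leq0.011y^8$ and $e_{0.44}(y)\leq0.0036y^8$. If $\omega\leq0.8$, the first bound and (\ref{mom}) give $I/\omega\geq0.005-0.0037$. Otherwise $\theta\geq0.44$, and the second gives $I/\omega\geq0.0023-0.0018$.

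If $k=4$, then $\tau=t_0$. Put $\rho=\sqrt{1-w}$, $\ell=2\rho-\tau$, $X=Y/\sqrt w$, and
$$
\delta=\frac{3(\tau-\rho)+\tau w}{4\sqrt w}.
$$
The inequality between arithmetic and geometric means gives $(Y-\tau w)(Y-\tau+\rho)_+^3\leq w^2(X-\delta)_+^4$. As $\ell\geq1.97\sqrt w$ and $\tau\sqrt w\leq0.42$,
$$
\frac{a_1^4I}{w^2}\geq\E[X^4-2(|X|-\delta)_+^4]-\Xi-\frac12\E(|X|+0.42)(|X|-1.97)_+^3,
$$
where
$$
\Xi=\tau\ell-\frac{\ell^2(1-\tau\ell)}w=\frac{\tau\ell(1+2\tau-3\rho)}{1+\rho}-\frac{\ell^2(\tau-1)^2}w .
$$
Since $(y+0.42)(y-1.97)_+^3\leq0.0007y^8$, the last term in the lower bound costs less than $0.0005$. The second expression of $\Xi$ shows that it increases with $w$. Hence, on the intervals $]0,0.1]$, $[0.1,0.135]$, and $[0.135,0.16]$, it is at most $0.097$, $0.122$, and $0.138$. On the same intervals, $\delta$ is at least $0.284$, $0.305$, and $0.325$. Proposition~\ref{quartic} completes the proof.
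\end{proof}

\begin{proof}[Proof of Proposition~\ref{quartic}]
Let $H$ be the cubic polynomial that agrees with $(\sqrt v-1)^5/\sqrt v$ to first order at $9$ and $25$. Then
$$
rH(r^2)-(r-1)^5=(r-3)^2(r-5)^2\,\frac{919r^3+14704r^2+5161r+960}{216000},
$$
and $H>0$ on $[0,1]$. Rounding up the coefficients of $H$, one obtains, for all $r>0$,
$$
(r-1)_+^5/r\leq0.00426r^6+0.3347r^4-3.205r^2+9.31 .
$$
Write $X=\sqrt W\,U$. The expectation to be estimated is
$$
\frac{\E W^2}5-\frac25\,\E\frac{(\sqrt W-\delta)_+^5}{\sqrt W},
$$
which is therefore at least
$$
\frac{\E W^2}5-\frac25\Big(\frac{0.00426}{\delta^2}\E W^3+0.3347\,\E W^2-3.205\delta^2+9.31\delta^4\Big).
$$
With $\sigma=\sum c_i^4$, one has $\E W^2=5\E X^4=(5-2\sigma)/3$ and
$$
\E W^3=7\E X^6=\frac{35}9-\frac{14}3\sigma+\frac{16}9\sum c_i^6\leq\frac{35-26\sigma}9 .
$$
The resulting bound is affine in $\sigma$. Evaluating it when $\sigma$ is $0$ or $1$, at the three given values of $\delta$, proves the proposition because the expectation increases with $\delta$.
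\end{proof}

\section{Cutting in the other directions}\label{s5}

This section is devoted to the following counterpart of Lemma~\ref{near}.

\begin{lem}\label{far}
Assume that Lemma~\ref{near} does not apply. If $k\leq3$, further assume that $a_1\leq0.83$ and $a_1+a_{k+1}\leq1/\tau$. Then $Q_{1,k+1}(\tau)>0$.
\end{lem}

Two continuous majorants are needed. Let $\mu(u)$ be $e^{-u^2/6}$ up to $u=2.13$ (approximately) and $1/u$ afterwards. Let $\kappa(u)$ be $e^{-u^2/14}$ up to $u=4.37\ldots$ and $4.88/u^2$ afterwards. In both cases, the junction is the last point where the two expressions agree. Then $|\sinc u|\leq\mu(u)$, and both $\log\mu$ and $\log\kappa$ are convex in $u^2$.

Put $\chi_0(u)=\chi(u,0)$. Up to a constant, this is the Bessel function of order $5/2$ divided by $u^{5/2}$. Its zeros are real, and the first is $5.76\ldots$ By their product expansions, $-\log\chi_0$ and $-\log\sinc$ are convex in $u^2$ up to the first zero of $\chi_0$ and $\sinc$.

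\begin{prop}\label{kernel}
Assume that $0\leq z\leq u$.
\begin{enumerate}
\item[(i)] If $u\leq5.7$, then $\chi(u,z)\geq0$. If also $z\leq\pi$, then $\chi(u,z)\geq\chi_0(u)\chi_0(z)$.
\item[(ii)] $|\chi(u,z)|\leq\kappa(u)\kappa(z)$.
\item[(iii)] If $u\geq5.5$, then $|\chi(u,z)|\leq18.5/u^3$.
\end{enumerate}
\end{prop}
\begin{proof}
The numbers $90/(\pi m)^4$ add up to $1$, and $1/(1-z^2/(\pi m)^2)$ is non-increasing in $m$ when $z<\pi$. If $u<\pi$, (i) is then Chebyshev's sum inequality applied to (\ref{chi3}). If $z<\pi\leq u$, only the first term of (\ref{chi3}) can be positive. Hence $\chi(u,z)\geq\chi_0(u)\sinc(z)/(1-z^2/\pi^2)\geq\chi_0(u)\chi_0(z)$. If $\pi\leq z$, all the terms are non-negative.

By (\ref{chi3}), $\chi(u,z)^2\leq\chi(u,u)\chi(z,z)$. By (\ref{chi1}),
$$
\chi(u,u)=\frac{45D(u)}{2u^4}=1-\frac{u^2}7+\frac{u^4}{105}-\cdots,\qquad D(u)=1+\sinc2u-2\sinc^2u .
$$
Comparing the alternating series gives $\chi(u,u)\leq e^{-u^2/7}$ on $[0,2.9]$. On $[2.9,4.38]$, $2u^4e^{-u^2/7}/45$ exceeds $D$ by more than $0.03$. Further, $D\leq1$ on $[4.37,2\pi]$, and beyond $2\pi$,
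$$
D(u)\leq1-u^{-2}+\sqrt{u^{-2}/4+u^{-4}}\leq1.0582 .
$$
Hence $\chi(u,u)\leq\kappa(u)^2$, which proves (ii).

If $z\geq u/2$, (iii) follows from (ii) because $\kappa(z)\leq5.16/z^2$. Otherwise, $|J(z)|$ and $|\sinc z|$ are at most $1-z^2/u^2$: they are at most $1-z^2/13$ on $[0,2.5]$ and $3/4$ beyond. Then (\ref{chi2}) gives $|\chi|\leq15(|J(u)|+|\sinc u|)/u^2\leq18.5/u^3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{far}]
Multiply the weights by $\pi/(2\tau)$, so that $\tau$ becomes $\pi/2$. Call $\alpha$ and $\beta$ the new values of $a_1$ and $a_{k+1}$, and call the weights of index greater than $k+1$ \emph{small}. Put $x=\alpha^2$ and $y=\beta^2$. Let $v$ be the sum of the squared small weights, and $N=kx+y+v$. Then $N=2.27$, except that $N$ may be less when
\begin{equation}\label{exc}
k=2,\ \alpha=\frac\pi4,\ y+v\geq0.95x\qquad\text{or}\qquad k=3,\ \alpha=\frac\pi{4.28},\ y+v\geq0.9x .
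\end{equation}
Moreover, $\alpha$ is at most $1.251$, $\pi/4$, $0.7341$, or $0.691$ when $k$ is $1$, $2$, $3$, or $4$, and
\begin{equation}\label{dom}
\beta\leq\alpha,\qquad\alpha+\beta\leq2N/\pi .
\end{equation}
The last inequality is automatic when $k\geq4$. It implies $\beta\leq0.723$.

Let $p$ be the density of the pair $(\alpha,\beta)$, and $q=-p'''$. The function $q$ is odd, Lipschitz, and compactly supported. By the Poisson summation formula,
$$
q\Big(\frac\pi2\Big)-q\Big(\frac{3\pi}2\Big)+q\Big(\frac{5\pi}2\Big)-\dots=\frac1\pi\big(-\hat p(1)+3^3\hat p(3)-5^3\hat p(5)+7^3\hat p(7)-\cdots\big).
$$
By Lemma~\ref{shape}, $r_3<3\pi/2$, so the left-hand side is at most $q(\pi/2)$. By Proposition~\ref{kernel}, $\hat p(3)>0$. It is therefore enough to show that
\begin{equation}\label{goal}
\sum_{j\text{ odd},\ j\neq3}R_j<1,\qquad\text{where}\quad R_j=\frac{j^3|\hat p(j)|}{27\,\hat p(3)},
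\end{equation}
and $R_7$ can be left out when $\hat p(7)\geq0$. Put
$$
B_j(c)=\frac{\kappa(jc)}{\chi_0(3c)}\qquad\text{and}\qquad C_j(c)=\frac{|\sinc jc|}{\sinc3c}.
$$
By Proposition~\ref{kernel},
\begin{equation}\label{Rj}
R_j\leq(j/3)^3B_j(\alpha)B_j(\beta)C_j(\alpha)^{k-1}\prod_{c\text{ small}}C_j(c).
\end{equation}
The functions $\log B_j$ and $\log C_1$ are convex in $c^2$ and vanish at $0$.

On each of the following intervals $[\gamma_0,\gamma]$, one has $C_j(c)\leq e^{-\lambda_jc^2}$.
$$
\begin{array}{l|cccc}
&\lambda_1&\lambda_5&\lambda_7&\lambda_9\\\hline
I_1=[0,0.35]&-1.393&2.66&6.66&12\\
I_2=[0.35,0.5]&-1.464&3.14&7.5&4.47\\
I_3=[0.5,0.6]&-1.538&4.08&2.66&3.6\\
I_4=[0.6,0.65]&-1.587&6.29&1.86&3.69\\
I_5=[0.65,0.674]&-1.614&4.16&1.63&4.4
\end{array}
$$
In each case, $c^{-2}\log C_j(c)$ is largest at an end of the interval, except for $j=9$ on $I_3$, where it is largest near $0.58$. When $j\geq11$, the convexity of $\log\mu$ and $-\log\sinc$ shows that one can take $\lambda_j=\gamma^{-2}\log(j\sin(3\gamma)/3)$. Four cases are now reviewed.

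\smallskip
\emph{Case 1: $\alpha\leq0.6$.} On $[0,0.6]$, one has $\log B_1(c)\leq0.59c^2$ and $\log C_1(c)\leq(4/3+0.568c^2)c^2$. Hence
$$
\log(27R_1)\leq0.59x+(4/3+0.568x)(2.27-x).
$$
The right-hand side increases on $[0,0.36]$, so $R_1\leq0.864$. On $[0,0.6]$ again, $B_5(c)\leq e^{-1.12c^2}$ and $C_5(c)\leq e^{-2.66c^2}$, which gives $R_5\leq0.034$. When $j\geq7$, both $B_j(c)$ and $C_j(c)$ are at most $e^{-\lambda_jc^2}$ with the constants of $I_3$. Thus $R_j\leq(j/3)^3e^{-2.27\lambda_j}$. It follows that $R_7\leq0.031$ and $R_9\leq0.008$, and that the remaining terms add up to at most $0.048$. The total is at most $0.985$.

\smallskip
In the other cases, the sum in (\ref{goal}) is bounded by a convex function of $(x,y,v)$. That function is considered on a region of one of the planes $N=2.27$, $\alpha=\pi/4$, or $\alpha=\pi/4.28$. The region is defined by linear inequalities and by the second inequality in (\ref{dom}), which removes a convex set. \emph{The maximum is therefore reached at one of the finitely many corners of the region.}

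\smallskip
\emph{Case 2: $k=5$ and $\alpha\geq0.62$.} Here $\alpha\leq0.674$, and the small weights are at most $\sqrt{(y+v)/2}<\pi/7$. By Proposition~\ref{kernel}(i), $\hat p(7)\geq0$. In (\ref{Rj}), bound the last product by $e^{1.464v}$ when $j=1$ and by $1$ otherwise. When $j\geq5$, bound $C_j(\alpha)$ by $3\sigma_j/(j\sin3\alpha)$, where $\sigma_5=0.227$, $\sigma_9=0.647$, and $\sigma_j=1$ beyond. When $j\geq9$, replace $\kappa(j\alpha)\kappa(j\beta)$ by $18.5/(j\alpha)^3$, as allowed by Proposition~\ref{kernel}(iii). The region is a triangle. At its corners, $(x,y)$ is $(0.454,0)$, $(0.3844,0)$, or $(0.3844,0.348)$. The resulting bound on the sum without $R_7$ is less than $0.99$, $0.93$, and $0.72$ there.

\smallskip
\emph{Case 3: $k\leq2$ and $\beta\geq0.65$.} Put $e=N-2x-2y$, which is at least $0.16$ by (\ref{dom}). The squared weights outside of the pair form a vector majorized by $(x,y,e,0,\dots,0)$. By the convexity of $\log\mu$, when $j\geq7$,
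$$
|\hat p(j)|\leq\kappa(j\alpha)\kappa(j\beta)\mu(j\alpha)\mu(j\beta)\mu(j\sqrt e)=\frac{4.88^2}{j^7(xy)^{3/2}\sqrt e}.
$$
The small weights satisfy $C_1(c)\leq\exp(lc^2)$, $C_5(c)\leq\exp(-\lambda c^2)$, and $\sinc3c\geq\exp(-Lc^2)$. Here, $(l,\lambda,L)$ is $(1.645,2.66,1.815)$ if $\beta\leq0.7$ and $(1.677,2.11,1.847)$ if $\beta\geq0.7$. The sum in (\ref{goal}) is then at most
\begin{multline*}
\frac{B_1(\alpha)B_1(\beta)}{27}\,C_1(\alpha)^{k-1}\exp(lv)+\frac{125}{27}B_5(\alpha)B_5(\beta)\Big(\frac{0.4243}{\sin3\alpha}\Big)^{k-1}\exp(-\lambda v)\\
+\frac{0.0175\exp(Lv)}{27\,(xy)^{3/2}\sqrt e\,\chi_0(3\alpha)\chi_0(3\beta)(\sinc3\alpha)^{k-1}} .
\end{multline*}
At the corners where $N=2.27$, either $\beta\in\{0.65,0.7\}$ and $\alpha\in\{\beta,2N/\pi-\beta\}$, or $\alpha=\beta=N/\pi$. When $k=2$, the corner such that $\alpha>\pi/4$ is replaced by the three corners of the region where $\alpha=\pi/4$. At all of these points, the bound is less than $0.97$.

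\smallskip
\emph{Case 4: the remaining vectors.} Each of them belongs to one of the rows of the table below, with $\beta\leq0.65$ when $k\leq2$. Its small weights are at most $0.674$. For $j\in\{5,7,9\}$, let $\sigma_j$ be the maximum of $|\sin j\alpha|$ over the range of $\alpha$ in that row, and put $\sigma_j=1$ when $j\geq11$. Put $\bar C_1=C_1(\alpha)$, and $\bar C_j=3\sigma_j/(j\sin3\alpha)$ when $j\geq5$. With the constants $\lambda_j$ of $I_m$, consider the convex function
$$
\Phi_m(x,y,v)=\sum_{j\text{ odd},\ j\neq3}(j/3)^3B_j(\alpha)B_j(\beta)\,\bar C_j^{\,k-1}e^{-\lambda_jv}.
$$
Split $v$ according to the intervals that contain the small weights. By (\ref{Rj}) and the convexity of the exponential, the sum in (\ref{goal}) is at most $\Phi_m$ for some interval $I_m=[\gamma_0,\gamma]$ that contains a small weight (or for $I_1$ if there is none). For that interval,
\begin{equation}\label{class}
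y\geq\gamma_0^2\quad\text{and}\quad v\geq\gamma_0^2 .
\end{equation}
The table gives an upper bound on $\Phi_m$ at all the corners of the region defined by the row, (\ref{dom}), and (\ref{class}). A dash indicates that the interval does not occur.
$$
\begin{array}{cll|ccccc}
k&\alpha&&I_1&I_2&I_3&I_4&I_5\\\hline
1&[0.6,1.251]&N=2.27,\ \beta\leq0.65&0.68&0.69&0.73&0.79&-\\
2&[0.6,\pi/4]&N=2.27,\ \beta\leq0.65&0.78&0.76&0.87&0.92&-\\
2&\pi/4&N\leq2.27,\ \beta\leq0.65,\ (\ref{exc})&0.78&0.91&0.91&0.87&-\\
3&[0.6,0.7341]&N=2.27&0.87&0.88&0.99&0.92&0.84\\
3&\pi/4.28&N\leq2.27,\ (\ref{exc})&0.87&0.89&0.97&-&-\\
4&[0.6,0.691]&N=2.27&0.91&0.91&0.84&0.73&-\\
5&[0.6,0.62]&N=2.27&0.85&0.80&-&-&-\\
6&[0.6,0.6151]&N=2.27&0.97&-&-&-&-
\end{array}
$$
Only five terms need to be evaluated at each corner. Indeed, put $\nu=k+v/\gamma^2$ if $\beta\geq0.35$, and $\nu=k-2+v/\gamma^2$ otherwise. The term of index $j\geq11$ is at most $(11/j)^\nu$ times the term of index $11$, and
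$$
\sum_{j\geq11\text{ odd}}\Big(\frac{11}j\Big)^\nu\leq1+\frac6{\nu-1}\Big(\frac{11}{12}\Big)^\nu .
$$
The largest entry, for instance, comes from the corner $(\alpha,\beta)=(0.7341,0.5)$. There, the terms of indices $1$, $5$, $7$, and $9$ are at most $0.683$, $0.052$, $0.160$, and $0.030$, and the others add up to less than $0.065$.

All the entries are less than $1$, which proves (\ref{goal}).
\end{proof}

Wide slabs can now be dealt with. Denote by $G(t)$ the probability that a centered Gaussian variable of variance $1/3$ exceeds $t$.

\begin{thm}\label{wide}
If $t\geq t_0$, then $M_d(t)=\max\{F_3(t),F_d(t)\}\leq\max\{F_3(t),G(t)\}$. In particular, $M_d(t_0)=F_3(t_0)$.
\end{thm}
\begin{proof}
It can be assumed that $t<\sqrt d$. Let $a$ be extremal at $t$. If its weights were not all equal, Lemmas~\ref{range}, \ref{near}, \ref{far}, and \ref{persist} would provide an index $j$ such that $Q_{1j}(t)>0$, contradicting (\ref{rot}). Hence $M_d(t)=F_n(t)$.

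The ratio $F_2/F_3$ decreases on $[0.8,\sqrt2]$ and is less than $1$ at $t_0$, so $n\geq3$. Assume that $4\leq n<d$. Add a weight $b$, and shrink the others equally in order to keep the norm. For all small enough $b$, Lemmas~\ref{near}, \ref{far}, and \ref{persist} show that $Q_{1,n+1}(t)>0$. By (\ref{rot}), $F(t)$ then increases with $b$, which is impossible. Therefore $n$ is $3$ or $d$.

Since $M_d(t)$ is non-decreasing in $d$, the inequality follows from the central limit theorem. Finally, $G(t_0)<0.035476<0.035481<F_3(t_0)$.
\end{proof}

\section{Narrower slabs of the hypercube}\label{s6}

Put $t_1=2\sqrt2-2$. Note that $F_2\geq F_1$ beyond $t_1$, with equality at $t_1$. The functions $F_2$ and $F_3$ cross once in $[t_1,t_0]$, at a number $t_2$ between $1.012$ and $1.013$.

\begin{lem}\label{narrow}
If $t_1\leq t\leq t_0$, then $M_d(t)=\max\{F_2(t),F_3(t)\}$.
\end{lem}
\begin{proof}
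Pick $t$ in $[t_1,t_0]$ where $M_d/\max\{F_2,F_3\}$ is largest, and assume that this ratio exceeds $1$. By Theorem~\ref{wide}, $t<t_0$. Let $a$ be extremal at $t$. Put $k=2$ if $t<t_2$ and $k=3$ otherwise. The derivative of $F/F_k$ at $t$ is non-positive. Hence, at $t$,
\begin{equation}\label{contra}
F>F_k,\qquad f>f_k,\qquad\frac Ff\leq\frac{\sqrt k-t}k .
\end{equation}
By (\ref{facet}), $a_i(1-a_it)\leq F/f$. Solving the resulting quadratic inequality shows that
\begin{equation}\label{gap}
\text{no weight belongs to }\Big]\frac1t-\frac1{\sqrt k},\frac1{\sqrt k}\Big[ .
\end{equation}

First assume that $a_1\geq1/\sqrt2$. Put $\rho=\sqrt{1-a_1^2}$ and $y=a_1-t$. Observe that $2a_1F\leq\E(S-a_1U_1+y)_+$. If $\rho\geq3|y|$, (\ref{stop}) gives $F\leq\P(a_1U_1+\rho U_2>t)$, which is excluded by (\ref{plane}). Therefore,
\begin{equation}\label{big}
\rho<3|y|\quad\text{and}\quad F\leq\frac1{2a_1}\Big(y_++\frac{\rho^2}{27|y|}\Big).
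\end{equation}
If $y\geq2/(27t)$, this yields $F\leq F_1$. If $0<y<2/(27t)$, it yields
$$
F<\frac{2y}{3a_1}\leq\min\Big\{\frac4{81t^2+6},\frac23(1-t)\Big\}<F_2,
$$
where the first term is used when $t\leq0.902$ and the second otherwise. Hence $y<0$. If $a_1\geq0.8$, then (\ref{big}) gives $F<1/24<F_2$ when $t\leq1$, and $F\leq1/(120(t-0.8))<F_3$ when $t\geq1$. The last inequality only has to be checked at $1$ and $t_0$, because $(t-0.8)F_3$ is log-concave. This proves that $a_1<0.8$ in all cases.

\smallskip
\emph{Case 1: $k=2$.} Assume again that $a_1\geq1/\sqrt2$. By (\ref{facet}), (\ref{contra}), and (\ref{gauss}), the quantity
$$
D=F_2+a_1(1+a_1t)f_2-\frac12\Big(1-\frac{t-a_1}\rho\Big)
$$
is negative. As a function of $a_1$, it vanishes at $1/\sqrt2$, and
$$
2D'=(1+2a_1t)(\sqrt2-t)-\frac{1-a_1t}{\rho^3}.
$$
The first term is greater than $0.97$. The inequality $\rho<3(t-a_1)$ persists when $a_1$ is decreased to $1/\sqrt2$. It bounds the subtracted term by $\sqrt{1+z^2}(1-z/3)$, where $z=a_1/\rho$ belongs to $[1,4/3]$. This is less than $0.95$. Hence $D\geq0$, a contradiction.

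By (\ref{gap}), all the weights are then at most $1/2$. Let $\varphi$ be the characteristic function of $S$, and $s=\pi/t$. Poisson summation of $f$ over the odd multiples of $t$ yields
\begin{equation}\label{pois}
4tf(t)\leq1-2\varphi(s)+2\sum_{m\geq2}(-1)^m\varphi(ms).
\end{equation}
By convexity, $\varphi(s)\geq\sinc^4(s/2)$ and $|\varphi(ms)|\leq(ms/2)^{-4}$. Therefore,
$$
4tf(t)\leq1-2\Big(\frac{2t}\pi\Big)^4\Big(\sin^4\frac\pi{2t}-0.0824\Big)\leq1-0.23t^4 .
$$
On $[t_1,t_2]$, this is less than $1-2(t-1/\sqrt2)^2=4tf_2(t)$, contradicting (\ref{contra}).

\smallskip
\emph{Case 2: $k=3$.} Here, $1.01\leq t\leq t_0$ and $3.013\leq s\leq3.111$. If $a_2\geq1/\sqrt3$, then $a_1=a_2$ by Lemma~\ref{lagr}, and Lemma~\ref{merge} contradicts (\ref{contra}). By (\ref{gap}), $a_2\leq0.413$. It is claimed that $f\geq\eta f_3$, that $\varphi(s)\geq e^{-L/t^2}$, and that the sum in (\ref{pois}) is at most $\epsilon$, with the following constants.
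$$
\begin{array}{c|ccc}
a_1&\eta&L&\epsilon\\\hline
{[0,0.64]}&1&1.83&0.0052\\
{[0.64,0.7]}&1.03&1.89&0.005\\
{[0.7,0.8]}&1.16&2.07&0.018
\end{array}
$$
The value of $\eta$ comes from (\ref{contra}) in the first row. In the others, it comes from
$$
a_1(1-a_1t)f\geq F_3-\exp\Big(-\frac{3(t+a_1)^2}{2(1-a_1^2)}\Big),
$$
a consequence of (\ref{facet}) and (\ref{mom}). Let $b$ be the largest value of $a_1$ in the row, and $\nu=(1-b^2)/0.413^2$. By convexity,
$$
\varphi(s)\geq\sinc(bs)\sinc(0.413s)^\nu\quad\text{and}\quad|\varphi(ms)|\leq(mbs)^{-1}(0.413ms)^{-\nu}\quad(m\geq3).
$$
Further, $\varphi(2s)\leq e^{-2s^2/3}$ in the first row and $\varphi(2s)\leq0$ in the others. This gives $L$ and $\epsilon$.

By (\ref{pois}), $4\eta tf_3(t)+2e^{-L/t^2}-1-2\epsilon$ is then non-positive. However, in each row this function of $t$ exceeds $0.004$ at both $1.01$ and $t_0$, and its second derivative is at most $2$ in between. It is therefore positive, a contradiction.
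\end{proof}

Milman's conjecture is obtained in the following form.

\begin{thm}\label{main}
Assume that $d\geq3$ and $t>0$. The least volume of
$$
\{x\in[-1,1]^d:|a\cdot x|\leq t\}
$$
over the unit vectors $a$ of $\mathbb{R}^d$ is $2^d(1-2M_d(t))$, where
$$
M_d(t)=\begin{cases}
F_1(t)&\text{if }t\leq2\sqrt2-2,\\
F_2(t)&\text{if }2\sqrt2-2\leq t\leq t_2,\\
\max\{F_3(t),F_d(t)\}&\text{if }t\geq t_2 .
\end{cases}
$$
In particular, it is reached when $a$ is parallel to a diagonal of a face of dimension $1$, $2$, $3$, or $d$.
\end{thm}
\begin{proof}
When $t\geq t_1$, this follows from Lemma~\ref{narrow} and Theorem~\ref{wide}. For any unit vector, $1-2F$ is concave on $[0,+\infty[$ and vanishes at $0$. By Lemma~\ref{narrow}, its value at $t_1$ is at least $t_1$. Hence $1-2F(t)\geq t$ on $[0,t_1]$.
\end{proof}

The first line of this formula is one of the conjectures from \cite{HTW}. The other is the following.

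\begin{cor}
Let $t_*=1.04288\ldots$ be the solution of $F_3=G$ in $[t_0,+\infty[$. If $t\geq t_*$, then $\P(\sum a_iU_i>t)\leq G(t)$ for every unit vector $a$, in every dimension.
\end{cor}
\begin{proof}
On $[t_0,\sqrt3[$, one has $-G'/G\leq3t+1/t<3/(\sqrt3-t)=f_3/F_3$. Hence $F_3/G$ decreases there, and the result follows from Theorem~\ref{wide}.
\end{proof}

Since $F_4/F_3$ increases on $[1,\sqrt3[$ and exceeds $1$ at $1.1$, the diagonals of the hypercube itself are optimal in every dimension as soon as $t\geq1.1$. The largest slabs are not addressed here. They cannot be handled in the same way because, by (\ref{C}), they are not always orthogonal to a diagonal of a face, even in the plane. It would also be interesting to know whether Theorem~\ref{main} has an analogue for the complex cube, whose narrow slabs are studied in \cite{KK2}. This would require a substitute for (\ref{mix}), on which Section~\ref{s3} rests.

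\end{document}
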